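\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\title{Log canonical thresholds and degenerate averaging operators of arbitrary corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Sobolev smoothing theorems for variable coefficient averaging operators, and more generally for Fourier integral operators, in every dimension and with no restriction on the type or corank of the degeneracy. The loss of derivatives on $L^2$ is at most half the amount by which the log canonical threshold of either projection of the canonical relation falls short of its largest possible value. When both projections have corank $r$ and minimal multiplicity, the loss is exactly $r/6$. This extends the Melrose--Taylor estimate to every corank. We also extend the Newton distance formula of Phong and Stein to quasi-homogeneous phases with finite projections in any number of variables, and we find the decay exponent of almost every homogeneous phase, in all dimensions and degrees. All of these estimates hold up to endpoints. The method is to write the trace of a high power of $T^*T$ as one oscillatory integral and to estimate the minimal exponent of its phase.
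\end{abstract}

\section{Introduction and theorem statements}

This paper concerns the smoothing of averaging operators whose curvature degenerates in several directions at once. We bound the loss of derivatives by an integrability index which is defined for every singularity, and for large classes of operators we determine the loss exactly. Neither translation invariance nor a restriction on the dimension is needed.

\subsection{Definitions and key concepts}

Our basic example is the average over a family of hypersurfaces in $\R^{n+1}$,
\[Tf(x)=\int_{\R^n}f(t,S(x,t))\,\phi(x,t)\,dt. \tag{1.1}\]
Here $x=(x',x_{n+1})$, $\phi\in C_c^\infty$, and $S$ is smooth and real with $\partial_{x_{n+1}}S\neq0$. Greenblatt [G2] studied the case $n=2$, $S=x_3-S_0(x'-t)$, with $S_0$ real analytic. He obtained generically sharp Sobolev estimates in terms of the integrability indices of $S_0$ and of its Hessian determinant. For $(1.1)$, the role of $\nabla S_0$ is played by the map
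\[\Gamma_x(t)=\nabla_{x'}S(x,t)/\partial_{x_{n+1}}S(x,t), \tag{1.2}\]
and the role of the Hessian determinant by the Jacobian of $\Gamma_x$. If this Jacobian never vanishes, then $T$ gains $n/2$ derivatives on $L^2$.

The operator $T$ is a Fourier integral operator of order $-n/2$, and we work in that generality. Let $\CC\subset(T^*\R^N\setminus0)\times(T^*\R^N\setminus0)$ be a smooth conic canonical relation, and let $\pi_L,\pi_R$ be its projections to the two factors. The {\it loss} $\sigma(p)$ at $p\in\CC$ is the infimum of the $\sigma$ with the following property: for some conic neighborhood $V$ of $p$, every operator of order zero associated to $\CC$, with compactly supported kernel and wave front relation in $V$, maps $L^2_\sigma$ to $L^2$. Global estimates follow by a microlocal partition of unity.

We also consider the oscillatory integral operators
\[T_\lambda f(x)=\int_{\R^n}e^{i\lambda\Phi(x,y)}\psi(x,y)f(y)\,dy,\qquad x\in\R^m, \tag{1.3}\]
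with $\Phi$ smooth and real. The {\it decay index} $\delta(\Phi,z)$ at $z\in\R^{m+n}$ is the supremum of the $\delta$ for which $z$ has a neighborhood $U$ such that, for all $\psi\in C_c^\infty(U)$ and $\lambda\geq1$,
\[\|T_\lambda\|_{L^2\to L^2}\leq C_\psi\lambda^{-\delta}. \tag{1.4}\]
The next definition gives a complex counterpart of the indices used in [G2].

\begin{definition}
Let $F$ be a polynomial map on $\R^a$. Its log canonical threshold $c(F,z)$ is the supremum of the $c\geq0$ for which $|F-F(z)|^{-2c}$ is integrable on a neighborhood of $z$ in $\C^a$. If $F$ is only smooth, $c(F,z)$ is the limit of the thresholds of its Taylor polynomials at $z$.
\end{definition}

The limit exists because maps agreeing to order $D$ have thresholds within $a/D$ of each other. For real analytic $F$ it is given by the same integrability condition. The threshold depends only on the ideal of formal power series generated by the components of $F-F(z)$. It is invariant under coordinate changes, and it is additive for maps in disjoint sets of variables. For these facts see [DK].

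For a map between spaces of equal dimension, the {\it corank} at $z$ is $\dim\ker dF(z)$, and the {\it multiplicity} is the codimension of the above ideal. A map of corank $r$ has multiplicity at least $2^r$, with equality for generic such maps.

\subsection{Sobolev theorems}

Our main theorem is the following. Note that a nonsingular projection has threshold $2N$.

\begin{theorem} Let $p\in\CC$.
\begin{enumerate}
\item One always has $\sigma(p)\leq N-\frac12\max\big(c(\pi_L,p),\,c(\pi_R,p)\big)$.
\item If $\pi_L$ and $\pi_R$ both have corank $r$ and multiplicity $2^r$ at $p$, then $\sigma(p)=r/6$.
\end{enumerate}
\end{theorem}

For averages over hypersurfaces, the first part takes the following form.

\begin{theorem} Suppose $c(\Gamma_x,t)\geq c>0$ for all $(x,t)$ in the support of $\phi$. Then the operator $(1.1)$ maps $L^p(\R^{n+1})$ to $L^p_s(\R^{n+1})$ whenever $(1/p,s)$ lies inside the triangle with vertices $(0,0)$, $(1/2,c/2)$ and $(1,0)$.
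\end{theorem}

Section 2 deals with sharpness. Whenever the real and complex integrability indices of a real analytic map agree, the $L^2$ estimate is the best one valid for all operators having that map as their $\Gamma_x$. The same is true of the whole right side of the triangle.

The classical bound at a point of corank $r$ is H\"ormander's $\sigma\leq r/2$ [H, Section 25.3]. Most sharper results are for corank one. The loss is $1/6$ for two-sided folds [MeT], [PaS], and at most $1/4$ for two-sided cusps [CoCu], [GrS3]. If only one projection is assumed to be a fold, a cusp or a swallowtail, the loss is at most $1/4$, $1/3$ or $3/8$ respectively [GrS1], [GrS2], [GrS3]. See also [Co], the survey [GrS4], and [Se] for Radon transforms of finite type. These papers contain endpoint estimates, which we do not recover. For translation invariant operators in $\R^3$, the $L^p$ region of [G2] can be larger than our triangle.

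\subsection{Theorems for oscillatory integral operators}

Theorem 1.1 will be deduced from the next two results. In the first, $m$ and $n$ are arbitrary, and the roles of $x$ and $y$ may be exchanged.

\begin{theorem} Let $z=(x_0,y_0)$ and $F(x)=\nabla_y\Phi(x,y_0)$. Then $\delta(\Phi,z)\geq\frac12c(F,x_0)$.
\end{theorem}

\begin{theorem} Let $m=n$, and give the $2n$ variables positive rational weights with sum $|\kappa|$. Let $P(x,y)$ be a real polynomial, quasi-homogeneous of degree one, with $P(x,0)=P(0,y)=0$. Assume that
\[\nabla_yP(x,0)\neq0\quad\text{and}\quad\nabla_xP(0,y)\neq0\qquad\text{for all }x,y\in\C^n\setminus\{0\}. \tag{1.5}\]
\begin{enumerate}
\item If all terms of the Taylor series of $\Phi-P$ have weighted degree greater than one, then $\delta(\Phi,0)=|\kappa|/2$.
\item If $\Phi-P$ is a polynomial of weighted degree less than one, then $\delta(\Phi,z)\geq|\kappa|/2$ for every $z$.
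\end{enumerate}
\end{theorem}

In part 1, $|\kappa|$ is the reciprocal of the Newton distance, so the formula is the one Phong and Stein [PS] proved for $m=n=1$. Condition $(1.5)$ involves only those terms of $P$ which are linear in $x$ or in $y$. The other terms are arbitrary. For homogeneous phases we can also allow unequal dimensions.

\begin{theorem} Let $m,n\geq1$ and $d\geq3$. For almost every real homogeneous polynomial $\Phi$ of degree $d$ on $\R^m\times\R^n$,
\[\delta(\Phi,0)=\min\Big(\frac{m+n}{2d},\,\frac m2,\,\frac n2\Big).\]
\end{theorem}

The theorem of [PS] was extended to smooth phases in [R] and [G1]. For $2+1$ variables see [T], [LT] and [X], and for global estimates with quasi-homogeneous phases see [KK]. The closest earlier work is that of Greenleaf, Pramanik and Tang [GrPT]. They found the sharp decay for generic homogeneous phases when $d\geq m+n$, and for generic cubics when $m=n=2$.

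All of these theorems come from one stability result. For a polynomial $P(x,y)$ and $k\geq2$, define a polynomial in $k(m+n)$ variables by
\[P^{[k]}(x_1,y_1,\dots,x_k,y_k)=\sum_{j=1}^k\big(P(x_j,y_j)-P(x_j,y_{j+1})\big),\qquad y_{k+1}=y_1. \tag{1.6}\]
Let $\alpha$ denote the minimal exponent at the origin, whose definition is recalled in section 3, and put
\[\Delta(P)=\limsup_{k\to\infty}\frac{\alpha(P^{[k]})}{2k}. \tag{1.7}\]
For a smooth $\Phi_0$, let $\Delta(\Phi_0)$ be the upper limit of $\Delta$ over its Taylor polynomials at the origin.

\begin{theorem} \
\begin{enumerate}
\item Let $\Phi_0$ be smooth and real, and let $\delta<\Delta(\Phi_0)$. There are $D$ and $\rho>0$ such that $(1.4)$ holds near the origin for every smooth real $\Phi$ whose Taylor polynomial of degree $D$ is within $\rho$ of that of $\Phi_0$. The neighborhood and the constant are uniform for such $\Phi$ in a bounded subset of $C^\infty$.
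\item Let $P$ be a complex polynomial, and consider the operators with kernels $e^{i\re(\zeta P)}\psi$ on $\C^m\times\C^n$, where $\zeta\in\C$. The supremum of the $\delta$ for which their norms are $O(|\zeta|^{-\delta})$, for all $\psi$ supported near the origin, is exactly $2\Delta(P)$. Moreover, the upper limit in $(1.7)$ is a limit.
\end{enumerate}
\end{theorem}

Part 1 is an analogue for operators of the stability theorems of Karpushkin [Ka] and of Demailly and Koll\'ar [DK]. Part 2 shows that $\Delta$ gives the true decay for all holomorphic polynomial phases. For a real phase it is in general only a lower bound.

The use of high powers of $T^*T$ is an old idea; see for instance [Ch] and [GrS3]. The deep input here is the restriction theorem for minimal exponents of Musta\c{t}\u{a} and Popa [MuP]. Cluckers and Nguyen [ClN] have related the semicontinuity of these exponents to exponential sums.

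\section{Sharpness and examples}

\subsection{Lower bounds for the norms}

Adding functions of $x$ alone or of $y$ alone to $\Phi$ does not change $\|T_\lambda\|$. So when working at the origin we may assume that
\[\Phi(x,0)=\Phi(0,y)=0. \tag{2.1}\]
If $\psi=1$ and $|\lambda\Phi|\leq1$ on $E\times E'$, then testing on characteristic functions gives
\[\|T_\lambda\|\geq\tfrac12(|E|\,|E'|)^{1/2}. \tag{2.2}\]
Below, $b$ denotes a small positive constant. Taking balls of radii $b$ and $1/\lambda$, we get $\delta(\Phi,0)\leq\min(m,n)/2$. If all Taylor terms of $\Phi$ have weighted degree at least one, the box with sides $b\lambda^{-\kappa_i}$ gives $\delta(\Phi,0)\leq|\kappa|/2$. These are the upper bounds in Theorems 1.4 and 1.5.

Now suppose $F(x)=\nabla_y\Phi(x,0)$ is real analytic and not identically zero. Let $c=c(F,0)$, and let $c_\R$ be the supremum of the $a$ for which $|F|^{-a}$ is integrable near $0$ in $\R^m$. By resolution of singularities, the part of $\{|F|<\epsilon\}$ in a small neighborhood of $0$ has measure at least $b\epsilon^{c_\R}$. One has $c_\R=c$ if, for instance, the components of $F$ are monomials, or are forms of one degree with no common complex zero other than $0$.

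If $|\Phi(x,y)|\leq C|F(x)|$, as for $\Phi=y\cdot F(x)$, take $E=\{|F|<b/\lambda\}$ and let $E'$ be a fixed ball. This gives $\delta(\Phi,0)\leq c_\R/2$, so Theorem 1.3 is an equality for such phases when $c_\R=c$.

For an arbitrary $\Phi$, take $E=\{|F|<\lambda^{-1/2}\}$ and $E'=\{|y|<b\lambda^{-1/2}\}$. Together with Theorem 1.3, this gives
\[\frac{n-c_\R}{4}\leq\frac n2-\delta(\Phi,0)\leq\frac{n-c}{2}. \tag{2.3}\]
So when $c_\R=c$, the threshold determines the loss within a factor of two, and there is no loss if and only if $c=n$.

For Theorem 1.2, let $S=x_{n+1}+x'\cdot F(t)$ with $F$ real analytic and $F(0)=0$, so that $\Gamma_x=F$. Let $\phi\geq0$ and $\phi(0,0)>0$. Let $f$ be the characteristic function of $E\times[-2/\lambda,2/\lambda]$, where $E=\{|t|<b:|F(t)|<1/\lambda\}$. Then $Tf$ is supported in a slab of width $C/\lambda$, and hence
\[\|Tf\|_{L^p_s}\geq b\lambda^s\|Tf\|_p\geq b'\lambda^{s-1/p}|E|.\]
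Boundedness from $L^p$ to $L^p_s$ therefore forces $s\leq c_\R(1-1/p)$. When $c_\R=c$, this is the right side of the triangle.

\subsection{Examples}

\noindent{\bf Example 1.} Suppose one projection has corank $r\geq1$ and finite multiplicity $\mu$ at $p$. Its ideal is generated by $2N-r$ coordinates and by $r$ power series in the remaining $r$ variables. By the inequality of de Fernex, Ein and Musta\c{t}\u{a} [dFEM], these $r$ series have threshold at least $r\mu^{-1/r}$. Hence, whatever the other projection may be,
\[\sigma(p)\leq\frac r2\big(1-\mu^{-1/r}\big). \tag{2.4}\]
Equality holds for $S=x_{r+1}+\sum_{i\leq r}x_it_i^e$, where $\mu=e^r$. At a generic point of corank $r$ the bound is $r/4$. For $r=1$ it is $(\mu-1)/2\mu$, which continues the sequence $1/4$, $1/3$, $3/8$.

\medskip
\noindent{\bf Example 2.} Theorem 1.2 gives a bound in terms of the Hessian determinant, in the spirit of [G2]. Let $F=\Gamma_x-\Gamma_x(t_0)$ be real analytic with Jacobian $H$, and suppose $|H|^{-2\eta}$ is integrable near $t_0$ in $\C^n$. A change of variables shows that $|F|^{-2a}|H|^2$ is integrable there for $a<n$. H\"older's inequality then gives $c(\Gamma_x,t_0)\geq n\eta/(1+\eta)$. If this holds throughout the support of $\phi$, then $T$ gains every $s<n\eta/(2+2\eta)$ derivatives on $L^2$. The maps $F=(t_1^e,\dots,t_n^e)$ show that this is sharp.

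\medskip
\noindent{\bf Example 3.} Let $\Phi=\sum_{i\leq n}(x_i^{d-1}y_i+x_iy_i^{d-1})+R(x,y)$ with $d\geq3$. Here $R$ is any real polynomial of degree at most $d$ whose terms of degree $d$ are at least quadratic in both $x$ and $y$. By Theorem 1.4, $\|T_\lambda\|\leq C_\epsilon\lambda^{-n/d+\epsilon}$ for every amplitude. The exponent is sharp when $R$ is homogeneous of degree $d$.

\medskip
\noindent{\bf Example 4.} It is not enough to assume $(1.5)$ at real points. The mixed part of $|x-y|^4$ satisfies the real version, with $|\kappa|/2=n/4$. But for $\Phi=(|x-y|^2-1)^2$, testing on a fixed bump function gives $\|T_\lambda\|\geq b\lambda^{-1/2}$ for suitable $\psi$. So part 2 of Theorem 1.4 would fail for $n\geq3$. The same phenomenon underlies Varchenko's example [V] of instability for scalar integrals.

\section{Minimal exponents and some consequences}

\subsection{Known properties}

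Let $G\not\equiv0$ be a complex polynomial with $G(0)=0$. Its Bernstein--Sato polynomial at the origin is the monic polynomial $B(s)$ of least degree for which
\[L(s)G^{s+1}=B(s)G^s, \tag{3.1}\]
where $L(s)$ is a differential operator, polynomial in $s$, with coefficients holomorphic near $0$. The roots of $B$ are negative rational numbers, and $-1$ is one of them. The {\it minimal exponent} $\alpha(G)$ is the negative of the largest root of $B(s)/(s+1)$, or $\infty$ if there is none. We put $\alpha(0)=0$. The exponent is unaffected by coordinate changes, nonzero constant factors, and extra variables on which $G$ does not depend. We use the following results.

\begin{enumerate}
\item[(A)] If $Y$ is a smooth subvariety through $0$, then $\alpha(G|_Y)\leq\alpha(G)$ [MuP, Theorem E(1)].
\item[(B)] On the nonzero polynomials of bounded degree vanishing at $0$, the function $\alpha$ is lower semicontinuous in the Zariski topology [MuP, Theorem E(2)].
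\item[(C)] For disjoint sets of variables, $\alpha(G_1(z)+G_2(w))=\alpha(G_1)+\alpha(G_2)$ [Sa], [MSS].
\item[(D)] If $G$ is quasi-homogeneous of degree one with positive weights, and has an isolated critical point at $0$, then $\alpha(G)$ is the sum of the weights [Y].
\item[(E)] If $F$ is a polynomial map with $F(0)=0$, then $\alpha(y\cdot F(x))=c(F,0)$ [Mu].
\item[(F)] Let $0$ be a critical point of $G$. On every sufficiently small neighborhood of $0$ in complex space, $-\alpha(G)$ is a pole of the meromorphic family of distributions $|G|^{2s}/\Gamma(s+1)$ [DLY].
\end{enumerate}

Properties (B) and (F) are needed only for Theorem 1.5 and part 2 of Theorem 1.6. The link with oscillatory integrals goes back to Malgrange [Ma]. We include the argument, since it is essential for us that the root $-1$ be discarded.

\begin{lemma} Let $G$ be real and let $\beta<\alpha(G)$. Then $\int e^{i\lambda G}\Psi=O(\lambda^{-\beta})$ for every smooth $\Psi$ supported sufficiently near $0$.
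\end{lemma}

\begin{proof} We may assume $G\not\equiv0$. The integral $I(\lambda)$ has an asymptotic expansion in terms $\lambda^{-\gamma}(\ln\lambda)^j$ with $\gamma>0$ [AGuV, Chapter 7]. For small negative $s$,
\[\int_0^\infty I(\lambda)\lambda^{-s-1}\,d\lambda=\Gamma(-s)e^{-i\pi s/2}\int(G+i0)^s\,\Psi.\]
A nonzero term with exponent $\gamma$ gives the continuation of the left side a pole at $s=-\gamma$. So it suffices to show that $(G+i0)^s$ has no pole with $\re s>-\alpha(G)$.

This family is holomorphic for $\re s>-\epsilon$, for some $\epsilon>0$, and it equals $1$ at $s=0$. It satisfies $(3.1)$ for large $\re s$, hence for all $s$. Putting $s=-1$ in $(3.1)$ away from the zeros of $G$ gives $L(-1)1=0$. Thus $(s+1)^{-1}L(s)(G+i0)^{s+1}$ is holomorphic at $s=-1$. When we use $(3.1)$ to continue to the left, the first pole can therefore only occur at a root of $B(s)/(s+1)$.
\end{proof}

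\subsection{The index $\Delta$ for two model phases}

\begin{lemma} If $P=y\cdot F(x)$, where $F$ is a polynomial map with $F(0)=0$, then $\Delta(P)\geq c(F,0)/2$.
\end{lemma}

\begin{proof} We have $P^{[k]}=\sum_j(y_j-y_{j+1})\cdot F(x_j)$. On the subspace $x_k=0$, $y_k=0$, the vectors $x_j$ and $u_j=y_j-y_{j+1}$ with $j<k$ are coordinates, and $P^{[k]}=\sum_{j<k}u_j\cdot F(x_j)$. By (A), (C) and (E), $\alpha(P^{[k]})\geq(k-1)c(F,0)$.
\end{proof}

\begin{lemma} If $P$ is as in Theorem 1.4, then $\alpha(P^{[k]})\geq k|\kappa|-n$. In particular, $\Delta(P)\geq|\kappa|/2$.
\end{lemma}

\begin{proof} Consider the maps $\pi_L=(x,\nabla_xP)$ and $\pi_R=(y,\nabla_yP)$ on $\C^{2n}$. They are quasi-homogeneous, and by $(1.5)$ they vanish only at the origin. Hence all their fibers are finite.

The critical point of $P^{[k]}$ at the origin is not isolated. We will make it isolated by changing one term. For $a\in(\C^*)^n$, define $G_a$ by $(1.6)$, but with $y_{k+1}=ay_1$, the product being taken coordinatewise. Write
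\[\eta=\nabla_yP(x_1,y_1),\qquad\eta'=\nabla_yP(x_k,y_{k+1}).\]
The critical points of $G_a$ are the solutions of
\begin{align*}
\pi_L(x_j,y_j)&=\pi_L(x_j,y_{j+1})\quad(1\leq j\leq k),\\
\pi_R(x_{j-1},y_j)&=\pi_R(x_j,y_j)\quad(2\leq j\leq k), \tag{3.2}
\end{align*}
together with $\eta=a\eta'$. Since the fibers of both maps are finite, $(3.2)$ shows that the pair $(y_1,\eta)$ determines $x_1,y_2,x_2,\dots,x_k,y_{k+1}$ successively, up to finitely many choices which do not depend on $a$.

We claim that some $G_a$ has only finitely many critical points. Suppose not. Then the variety of pairs $(a,z)$ with $\nabla G_a(z)=0$ has an irreducible component $W$ of dimension greater than $n$ whose projection to $(\C^*)^n$ is dominant. By Euler's identity, $G_a(z)=0$ on $W$. Differentiating along $W$ gives
\[0=\sum_i\partial_{a_i}G_a\,da_i=-\sum_iy_{1,i}\,\eta_i\,\frac{da_i}{a_i}.\]
The $da_i$ are independent at a general point of $W$. So for each $i$, at least one of $y_{1,i}$ and $\eta_i$ vanishes identically on $W$.

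Let $u_i$ be the one that does not, and let $u_i=a_i$ if both vanish. The $n$ numbers $u_i$ determine $(y_1,\eta)$, and hence determine $z$, $y_{k+1}$ and $\eta'$ up to finitely many choices. At a general point of $W$ they then determine $a$ as well, since each $a_i$ equals $y_{k+1,i}/y_{1,i}$, or $\eta_i/\eta_i'$, or $u_i$. Thus $\dim W\leq n$, a contradiction.

For the $a$ given by the claim, (D) yields $\alpha(G_a)=k|\kappa|$. Every monomial of $P$ contains both an $x$ variable and a $y$ variable. So $G_a-P^{[k]}=y_1\cdot g(z)$ for a polynomial map $g$ with $g(0)=0$. Hence $G_a$ is the restriction of $P^{[k]}(z)+v\cdot w$ to the smooth subvariety $v=y_1$, $w=g(z)$. By (A), (C) and (D), $k|\kappa|\leq\alpha(P^{[k]})+n$.
\end{proof}

\section{The proof of Theorem 1.6}

We will repeatedly use the following observation. By Fourier inversion, a function $h(x,y)$ is a superposition of products $e^{ix\cdot\xi}e^{iy\cdot\eta}$. So if $\|K\|$ denotes the $L^2$ norm of the operator with kernel $K$, then
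\[\|hK\|\leq C\|\widehat h\|_{L^1}\|K\|. \tag{4.1}\]
In particular, an estimate for one amplitude equal to $1$ near a point implies the same estimate for all amplitudes supported near that point, uniformly over bounded sets in $C_c^\infty$.

\subsection{Polynomial perturbations}

Let $\delta<\Delta(\Phi_0)$. Choose $D$ so that the Taylor polynomial $P$ of degree $D$ of $\Phi_0$ satisfies
\[\Delta(P)>\delta':=\delta+(m+n)/D.\]
Identify the real polynomials $w(x,y)$ of degree at most $D$ with $\R^M$. Since $M$ does not depend on $k$, we may fix $k$ so that
\[\alpha(P^{[k]})>2k\delta'+M. \tag{4.2}\]
Let $\chi_1(x)$, $\chi_2(y)$ and $\omega(w)$ be nonnegative bump functions equal to $1$ near $0$. Let $T_w$ be the operator with kernel $e^{i\lambda(P+w)}\chi_1(x)\chi_2(y)$. Writing out the trace, we get
\[\|T_w\|^{2k}\leq\tr(T_w^*T_w)^k=\int e^{i\lambda(P+w)^{[k]}(z)}\prod_{j=1}^k\chi_1(x_j)^2\chi_2(y_j)^2\,dz. \tag{4.3}\]
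We regard $G(z,w)=(P+w)^{[k]}(z)$ as a polynomial in $z$ and $w$ together. Its restriction to $w=0$ is $P^{[k]}$. So $\alpha(G)>2k\delta'+M$ by (A) and $(4.2)$. Integrate $(4.3)$ against $\omega(w)$. If the three bump functions have small enough supports, Lemma 3.1 gives
\[\int\|T_w\|^{2k}\omega(w)\,dw\leq C\lambda^{-2k\delta'-M}. \tag{4.4}\]

If $|w-w'|\leq1/\lambda$, then $e^{i\lambda(w-w')}$ is bounded in $C^\infty$ on a fixed neighborhood of the support of $\chi_1\chi_2$. Hence $\|T_w\|\leq C\|T_{w'}\|$ by $(4.1)$. Choose $\rho$ so that $\omega=1$ on $\{|w|\leq3\rho\}$. For $|w|\leq2\rho$ and large $\lambda$, we restrict $(4.4)$ to the ball of radius $1/\lambda$ about $w$. This ball has volume comparable to $\lambda^{-M}$, so
\[\|T_w\|\leq C\lambda^{-\delta'}\qquad\text{uniformly for }|w|\leq2\rho. \tag{4.5}\]

\subsection{Smooth perturbations}

Suppose the Taylor polynomial of degree $D$ of $\Phi$ at $0$ is within $\rho$ of $P$. For $z_0$ in a neighborhood $U$ of $0$, we can then write
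\[\Phi(z_0+z)=P(z)+w(z)+R(z),\qquad|w|\leq2\rho,\]
where $R$ vanishes to order $D+1$ at $z=0$.

Let $\psi\in C_c^\infty(U)$ and $\ell=\lambda^{-1/D}$. By a smooth partition of unity, split $\psi$ into $O(\ell^{-m-n})$ pieces $\psi_\nu$ adapted to balls of radius $\ell$ with centers $z_\nu\in U$. Let $w_\nu$ and $R_\nu$ correspond to $z_0=z_\nu$. Since $\lambda\ell^D=1$, the functions
\[h_\nu(z)=\psi_\nu(z_\nu+z)e^{i\lambda R_\nu(z)}\]
are such that the $h_\nu(\ell z)$ form a bounded set in $C_c^\infty$. Therefore $\|\widehat{h_\nu}\|_{L^1}\leq C$.

For large $\lambda$, we have $\chi_1\chi_2=1$ on the support of $h_\nu$. After a translation, the kernel of the $\nu$th piece of $T_\lambda$ is thus $h_\nu$ times that of $T_{w_\nu}$. By $(4.1)$ and $(4.5)$,
\[\|T_\lambda\|\leq C\lambda^{(m+n)/D}\lambda^{-\delta'}=C\lambda^{-\delta}.\]
The choice of $U$ and $C$ used only bounds on finitely many derivatives of $\Phi$. This proves part 1.

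\subsection{Holomorphic phases}

Let $2\delta_0$ be the supremum in part 2. We may assume $P$ is not a sum of a function of $x$ and a function of $y$, since otherwise $\delta_0=\Delta(P)=0$.

For the real phase $\Phi_\theta=\re(e^{i\theta}P)$, the complexification of $\Phi_\theta^{[k]}$ is
\[\tfrac12e^{i\theta}P^{[k]}(z)+\tfrac12e^{-i\theta}\overline{P}^{[k]}(z').\]
Here $\overline P$ has the conjugate coefficients, and $z,z'$ are independent variables. By (C), $\Delta(\Phi_\theta)=2\Delta(P)$. Part 1 and the compactness of the circle give $\delta_0\geq\Delta(P)$.

Conversely, let $0<\delta<\delta_0$, and put $I(\zeta)=\int e^{i\re(\zeta P^{[k]})}\Psi$, with $\Psi$ smooth and supported near $0$. Expanding $\Psi$ in a Fourier integral writes $I(\zeta)$ as a superposition of traces like $(4.3)$, with unitary multiplication operators between the $2k$ factors. We estimate two of the factors in the Hilbert--Schmidt norm and the others in the operator norm. This gives $|I(\zeta)|\leq C|\zeta|^{-4(k-1)\delta}$. By the formula for the Fourier transform of $|w|^{2s}$ in the plane, for small negative $s$ we have
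\[\frac1{\Gamma(s+1)}\int|P^{[k]}|^{2s}\,\Psi=\frac{4^s}{\pi\Gamma(-s)}\int_\C|\zeta|^{-2s-2}I(\zeta)\,d\zeta.\]
The right side is holomorphic for $-2(k-1)\delta<\re s<0$. By (F), $\alpha(P^{[k]})\geq2(k-1)\delta$. So the lower limit of $\alpha(P^{[k]})/2k$ is at least $\delta_0$, and part 2 follows.

\section{The proofs of Theorems 1.1--1.5}

\subsection{Theorems 1.3 and 1.4}

The index $\delta(\Phi,0)$ is unchanged if we dilate the coordinates or multiply $\Phi$ by a positive constant. So part 1 of Theorem 1.6 has the following consequence:
\[\text{if such rescalings of $\Phi$ converge in $C^\infty$ to $\Phi_0$, then }\delta(\Phi,0)\geq\Delta(\Phi_0). \tag{5.1}\]

For Theorem 1.3, move $z$ to the origin and assume $(2.1)$. As $s\to0$, the functions $s^{-1}\Phi(x,sy)$ converge to $\Phi_0=y\cdot F(x)$. The Taylor polynomials of $\Phi_0$ are $y\cdot F_D(x)$, where $F_D$ runs over those of $F$. Lemma 3.2 and Definition 1.1 give $\Delta(\Phi_0)\geq c(F,0)/2$, and the theorem follows from $(5.1)$.

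For Theorem 1.4, consider the rescalings $s^{-1}\Phi(s^{\kappa_1}z_1,\dots,s^{\kappa_{2n}}z_{2n})$. They converge to $P$ as $s\to0$ in part 1, and as $s\to\infty$ in part 2. So $\delta(\Phi,0)\geq|\kappa|/2$ by Lemma 3.3. The hypothesis of part 2 is preserved by translations, which gives the bound at every point. The reverse inequality in part 1 was shown in section 2.1.

\subsection{Theorem 1.5}

By symmetry we may assume $n\leq m$. We first find one form with the required value of $\Delta$. For $1\leq j\leq d-1$, consider the following polynomial in $j+1$ scalar variables:
\[Q_j(x,y)=y\sum_{i=1}^jx_i^{d-1}+y^{d-1}\sum_{i=1}^jx_i.\]
We claim that $\Delta(Q_j)\geq(j+1)/2d$. For $j=1$ this is Lemma 3.3, so let $j\geq2$.

At each nonzero complex point, the function $x\mapsto\partial_yQ_j$ is either nonsingular or has a nondegenerate critical point. In both cases its threshold is $1$. For the real phase $\re Q_j$ on $\C^j\times\C$, the threshold in Theorem 1.3 is then $2$, by additivity. So the decay index of $\re Q_j$ is at least $1$ away from the origin.

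Now take a radial amplitude and decompose it dyadically. A rotation reduces us to $\zeta>0$. For $0<\beta<(j+1)/d\leq1$, rescaling bounds the norm of the piece with $|z|\sim2^{-l}$ by
\[C2^{-l(j+1)}(|\zeta|2^{-ld})^{-\beta}.\]
The sum over $l\geq0$ is $O(|\zeta|^{-\beta})$. Part 2 of Theorem 1.6 proves the claim.

Write $\min(m,(d-1)n)=j_1+\dots+j_n$ with $1\leq j_\nu\leq d-1$. Let $Q$ be the sum of the $Q_{j_\nu}$ in disjoint sets of variables. Since $(1.7)$ is a limit, (C) gives
\[\Delta(Q)\geq\sum_\nu\frac{j_\nu+1}{2d}=\min\Big(\frac{m+n}{2d},\frac n2\Big).\]
By (B), for each $k$ the forms $\Phi$ with $\alpha(\Phi^{[k]})>\alpha(Q^{[k]})-1$ include a nonempty Zariski open set. Almost every real form lies in all of these sets. Such a form satisfies $\delta(\Phi,0)\geq\Delta(\Phi)\geq\Delta(Q)$. The reverse inequality was shown in section 2.1.

\subsection{Theorems 1.1 and 1.2}

We use the standard reduction to oscillatory integral operators; compare [GrS1]. A linear canonical relation is the direct sum of a symplectic graph and a product of two Lagrangian subspaces [H, Section 21.2]. Hence there are Lagrangian planes $L_1,L_2$ in the two factors such that $L_1\oplus L_2$ is transverse to $T_p\CC$. Since this condition is open, we may take $L_1$ and $L_2$ transverse to the cotangent fibers. Both covectors at $p$ are nonzero, so after separate changes of coordinates in $x$ and $y$ we have $L_1=\{d\xi=0\}$ and $L_2=\{d\eta=0\}$.

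Then $(\xi,\eta)$ are coordinates on $\CC$ near $p$. There is a function $\Phi(\xi,\eta)$, homogeneous of degree one, such that up to signs
\[\pi_L=(\nabla_\xi\Phi,\xi),\qquad\pi_R=(\nabla_\eta\Phi,\eta). \tag{5.2}\]
By [H, Proposition 25.1.3], the Fourier transform of the kernel of an operator of order zero is $e^{i\Phi}a$, where $a$ is a symbol of order $-N/2$. Up to a rapidly decreasing error, $a$ is supported in a small cone about $z=(\xi(p),\eta(p))$, and on this cone $|\xi|\sim|\eta|$.

After rescaling, the part of the operator with $|\xi|\sim\lambda$ is $\lambda^{N/2}T_\lambda$, with amplitudes bounded in $C_c^\infty$. The dyadic parts are almost orthogonal, and by homogeneity the decay index is constant along the ray through $z$. This gives $\sigma(p)\leq N/2-\delta(\Phi,z)$. Taking $a$ elliptic at $p$ and using $(4.1)$ gives the converse. Thus
\[\sigma(p)=\frac N2-\delta(\Phi,z). \tag{5.3}\]

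By $(5.2)$ and additivity, $c(\pi_R,p)$ equals $N$ plus the threshold appearing in Theorem 1.3. So $(5.3)$ gives $\sigma(p)\leq N-c(\pi_R,p)/2$. The same argument applies to $\pi_L$, and part 1 of Theorem 1.1 is proved.

For part 2, rename the variables $(x,y)$, move $z$ to the origin and assume $(2.1)$. The mixed Hessian has corank $r$. So after linear changes of coordinates, $\Phi=x'\cdot y'+O(|(x,y)|^3)$, where $x=(x',x'')$, $y=(y',y'')$ and $x'',y''\in\R^r$. Give $x',y'$ the weight $1/2$ and $x'',y''$ the weight $1/3$. The part of $\Phi$ of weighted degree one is
\[P=x'\cdot y'+P_3(x'',y''),\]
where $P_3$ is a cubic form. All other terms have higher weighted degree.

Solving $\nabla_{y'}\Phi(x,0)=0$ gives $x'=O(|x''|^2)$. So the multiplicity of $\pi_R$ is that of $r$ power series in $x''$, of order at least two, with quadratic parts $\nabla_{y''}P_3(x'',0)$. It equals $2^r$ exactly when these quadratic forms have no common complex zero other than $0$ [F, Section 12.4]. The same applies to $\pi_L$. Hence $(1.5)$ holds, and Theorem 1.4 gives
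\[\delta(\Phi,0)=\frac{N-r}2+\frac r3.\]
By $(5.3)$, $\sigma(p)=r/6$.

Finally we prove Theorem 1.2. The canonical relation of $(1.1)$ is parametrized by $(x,t,\theta)$ with $\theta\neq0$, and $\pi_L=(x,\theta\nabla_xS)$. We may use $x$, $\tau=\theta\,\partial_{x_{n+1}}S$ and $t$ as coordinates. The ideal of $\pi_L$ at a point is generated by $x-x_0$, $\tau-\tau_0$ and $\Gamma_{x_0}(t)-\Gamma_{x_0}(t_0)$. So its threshold is at least $n+2+c$. Theorem 1.1 with $N=n+1$ bounds the loss by $(n-c)/2$.

Since $T$ has order $-n/2$, it maps $L^2$ to $L^2_s$ for all $s<c/2$. It is also bounded on every $L^p$, because $\partial_{x_{n+1}}S\neq0$. Interpolation gives the triangle and completes the proof.

\section{References}

\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[AGuV] V. Arnold, S. Gusein-Zade, A. Varchenko, {\it Singularities of differentiable maps}, Volume II, Birkh\"auser, 1988.

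[Ch] M. Christ, {\it Hilbert transforms along curves I. Nilpotent groups}, Ann. of Math. {\bf 122} (1985), 575--596.

[ClN] R. Cluckers, K. H. Nguyen, {\it Combining Igusa's conjectures on exponential sums and monodromy with semi-continuity of the minimal exponent}, arXiv:2005.04197.

[Co] A. Comech, {\it Optimal regularity of Fourier integral operators with one-sided folds}, Comm. Partial Differential Equations {\bf 24} (1999), 1263--1281.

[CoCu] A. Comech, S. Cuccagna, {\it Integral operators with two-sided cusp singularities}, Internat. Math. Res. Notices (2000), 1225--1242.

[DLY] D. Davis, A. C. L\H{o}rincz, R. Yang, {\it Archimedean zeta functions, singularities, and Hodge theory}, arXiv:2412.07849.

[dFEM] T. de Fernex, L. Ein, M. Musta\c{t}\u{a}, {\it Multiplicities and log canonical threshold}, J. Algebraic Geom. {\bf 13} (2004), 603--615.

[DK] J.-P. Demailly, J. Koll\'ar, {\it Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. {\bf 34} (2001), 525--556.

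[F] W. Fulton, {\it Intersection theory}, second edition, Springer, 1998.

[G1] M. Greenblatt, {\it Sharp $L^2$ estimates for one-dimensional oscillatory integral operators with $C^\infty$ phase}, Amer. J. Math. {\bf 127} (2005), 659--695.

[G2] M. Greenblatt, {\it Hessian determinants and averaging operators over surfaces in $\R^3$}, arXiv:2112.01461.

[GrPT] A. Greenleaf, M. Pramanik, W. Tang, {\it Oscillatory integral operators with homogeneous polynomial phases in several variables}, J. Funct. Anal. {\bf 244} (2007), 444--487.

[GrS1] A. Greenleaf, A. Seeger, {\it Fourier integral operators with fold singularities}, J. Reine Angew. Math. {\bf 455} (1994), 35--56.

[GrS2] A. Greenleaf, A. Seeger, {\it Fourier integral operators with cusp singularities}, Amer. J. Math. {\bf 120} (1998), 1077--1119.

[GrS3] A. Greenleaf, A. Seeger, {\it Oscillatory integral operators with low-order degeneracies}, Duke Math. J. {\bf 112} (2002), 397--420.

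[GrS4] A. Greenleaf, A. Seeger, {\it Oscillatory and Fourier integral operators with degenerate canonical relations}, Publ. Mat., Vol. Extra (2002), 93--141.

[H] L. H\"ormander, {\it The analysis of linear partial differential operators}, Volumes III and IV, Springer, 1985.

[KK] M. Kang, J. Kim, {\it Sharp global $L^2$ estimates for oscillatory integral operators with quasi-homogeneous phases}, arXiv:2610.36969.

[Ka] V. N. Karpushkin, {\it A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables}, J. Soviet Math. {\bf 35} (1986), 2809--2826.

[LT] J. Lang, W. Tang, {\it Decay rates for $(2+1)$-dimensional oscillatory integral operators with homogeneous polynomial phases}, arXiv:2608.06178.

[Ma] B. Malgrange, {\it Int\'egrales asymptotiques et monodromie}, Ann. Sci. \'Ecole Norm. Sup. {\bf 7} (1974), 405--430.

[MSS] L. Maxim, M. Saito, J. Sch\"urmann, {\it Thom--Sebastiani theorems for filtered $\mathcal D$-modules and for multiplier ideals}, Int. Math. Res. Not. (2020), 91--111.

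[MeT] R. Melrose, M. Taylor, {\it Near peak scattering and the corrected Kirchhoff approximation for a convex obstacle}, Adv. Math. {\bf 55} (1985), 242--315.

[Mu] M. Musta\c{t}\u{a}, {\it Bernstein--Sato polynomials for general ideals vs. principal ideals}, Proc. Amer. Math. Soc. {\bf 150} (2022), 3655--3662.

[MuP] M. Musta\c{t}\u{a}, M. Popa, {\it Hodge ideals for $\mathbb Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma {\bf 8} (2020), e19.

[PaS] Y. Pan, C. D. Sogge, {\it Oscillatory integrals associated to folding canonical relations}, Colloq. Math. {\bf 60/61} (1990), 413--419.

[PS] D. H. Phong, E. M. Stein, {\it The Newton polyhedron and oscillatory integral operators}, Acta Math. {\bf 179} (1997), 105--152.

[R] V. Rychkov, {\it Sharp $L^2$ bounds for oscillatory integral operators with $C^\infty$ phases}, Math. Z. {\bf 236} (2001), 461--489.

[Sa] M. Saito, {\it On microlocal $b$-function}, Bull. Soc. Math. France {\bf 122} (1994), 163--184.

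[Se] A. Seeger, {\it Radon transforms and finite type conditions}, J. Amer. Math. Soc. {\bf 11} (1998), 869--897.

[T] W. Tang, {\it Decay rates of oscillatory integral operators in ``$1+2$'' dimensions}, Forum Math. {\bf 18} (2006), 427--444.

[V] A. N. Varchenko, {\it Newton polyhedra and estimation of oscillating integrals}, Funct. Anal. Appl. {\bf 10} (1976), 175--196.

[X] S. Xu, {\it Sharp decay estimates for $(2+1)$-dimensional oscillatory integral operators via Newton height}, arXiv:2607.16185.

[Y] T. Yano, {\it On the theory of $b$-functions}, Publ. Res. Inst. Math. Sci. {\bf 14} (1978), 111--202.

\end{document}
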